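\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[T1]{fontenc}
\calclayout

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\P}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{plain}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm}{\thistheoremname}
\newenvironment{namedthm}[1]
 {\renewcommand{\thistheoremname}{#1}\begin{genericthm}}{\end{genericthm}}

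\title{Singular K\"ahler spaces are stratified symplectic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact K\"ahler space, with no restriction on its singularities, is a stratified symplectic space in the sense of Sjamaar and Lerman: it carries a dense Poisson algebra of continuous functions whose symplectic leaves are its Whitney strata. We also prove the theorems of Darboux and Moser for such spaces. Each point has a neighbourhood which is symplectically a ball times a cone, and cohomologous K\"ahler forms are symplectically equivalent. These results rest on a symplectic version of Thom's first isotopy lemma. With it we show that a symplectic homeomorphism, smooth on each stratum, carries any compact complex analytic subset of a K\"ahler manifold to a set with commutative tangential control data.
\end{abstract}

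\maketitle

\section{Introduction}
\subsection{Motivation and background}
Sjamaar and Lerman \cite{SL} showed that the reduced space $\mu^{-1}(0)/G$ of a Hamiltonian action of a compact group is a \emph{stratified symplectic space}. Its strata are symplectic manifolds, and their Poisson brackets fit together into a bracket on an algebra of continuous functions. Locally the space is a product of a ball and a cone. Zimhony \cite{Z} showed that $\mu^{-1}(0)$ has \emph{commutative tangential control data}: tubular neighbourhoods of the strata whose scalar multiplications preserve the strata and commute. All of this comes from the local normal form of the action, which makes $\mu^{-1}(0)$ smoothly locally trivial with conical fibers.

Singular projective varieties, and more generally K\"ahler spaces, are the other basic family of spaces with symplectic strata. They have no such normal form.

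\begin{question}
Is every compact K\"ahler space a stratified symplectic space? Does it have a conical local model, and is its symplectic geometry unchanged by equisingular deformations and by a change of the K\"ahler form within its class?
\end{question}

With the smooth structure inherited from an ambient manifold, the answers are negative already for plane curves.
\begin{itemize}
\item On $\{z_1z_2=0\}$ the bracket of $\operatorname{Re}z_1$ and $\operatorname{Im}z_1$ is $1$ on one branch and $0$ on the other, so it is not continuous.
\item No diffeomorphism of $\C^2$ takes the cusp $\{z_2^2=z_1^3\}$ to a cone.
\item Four lines through a point have a cross ratio, which prevents an equisingular family from being trivialized by $C^1$ diffeomorphisms \cite{W}.
\end{itemize}

The positive results known to us need either smoothness or a smooth local model. An isotopy of symplectic submanifolds is induced by a Hamiltonian isotopy \cite[Proposition~0.3]{ST}, \cite{ACL}. Normal crossing singularities are treated by Farajzadeh Tehrani, McLean and Zinger \cite{FMZ}. Karshon, Tukachinsky and Zimhony \cite{KTZ} prove a Moser trick and a neighbourhood theorem, by diffeomorphisms, for a class of stratified subspaces, and Zimhony \cite{Z2} constructs Weinstein neighbourhoods of conical Lagrangians. L\^e, Somberg and Van\v{z}ura \cite{LSV} study stratified spaces on which a Poisson algebra is given.

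If the symplectic form is ignored and homeomorphisms are allowed, the corresponding facts are classical. They are Thom's isotopy lemma \cite{M,V} and Goresky's deformation of a Whitney stratified set to one with conical singularities \cite{G}.

\subsection{Results and methods}
We answer all parts of the question affirmatively, using \emph{stratified symplectomorphisms}. These are homeomorphisms which restrict to a symplectic diffeomorphism on every stratum. For a subset of a manifold, the complement counts as a stratum. In the statements below, complex spaces are reduced and carry any Whitney stratification with complex analytic strata.

\begin{namedthm}{Theorem \ref{poisson}}
Every compact K\"ahler space is a stratified symplectic space. Its Poisson algebra can be chosen dense in the continuous functions, with complete Hamiltonian flows, and with the components of the strata as symplectic leaves.
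\end{namedthm}

The algebra is obtained from a global normal form.

\begin{namedthm}{Theorems \ref{conical} and \ref{darboux}}
Let $X$ be a compact complex analytic subset of a K\"ahler manifold $M$. A stratified symplectomorphism of $M$, arbitrarily close to the identity, takes $X$ to a set with commutative tangential control data. Near each point of $X$, the pair $(M,X)$ is stratified symplectomorphic to
\[
\bigl(\R^{2k}\times\R^{2m},\ \R^{2k}\times\operatorname{Cone}(K)\bigr)
\]
with the standard symplectic form, where $K\subset S^{2m-1}$ has contact strata.
\end{namedthm}

The symplectic geometry so described is stable.

\begin{namedthm}{Corollaries \ref{ehresmann} and \ref{moser}}
The members of a connected Whitney equisingular family of compact complex analytic subsets of a K\"ahler manifold are related by ambient stratified symplectomorphisms. Two cohomologous K\"ahler forms on a compact complex space are related by a stratified symplectomorphism.
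\end{namedthm}

In particular, in such a family both the regular parts and the complements are symplectomorphic in the usual sense. We prove everything for a class of real stratified sets (Definition \ref{symplectic}), in which every compact K\"ahler space can be placed. Our Poisson algebra depends on choices, and we do not prove that it is unique up to isomorphism.

The main tool is a symplectic isotopy lemma (Theorem \ref{isotopy}). We follow Verdier's method of rugose vector fields \cite{V}, but Hamiltonian vector fields cannot be patched by partitions of unity. Instead we correct the Hamiltonian along one stratum at a time, by a function which \emph{vanishes} on that stratum. This is possible because the stratum is symplectic. Such a function can be cut off in an arbitrarily thin neighbourhood with only a bounded increase of its gradient, so Verdier's estimates survive.

To obtain the normal form, we replace $X$ near a stratum by the cone over its link at a small radius, as in \cite{G}, and let the radius tend to zero. This is an isotopy of infinite duration. Whitney's condition (b) shows that each point moves only for a finite time. Commutativity comes from a conjugation similar to that of \cite[Section~5]{Z}. Finally, the normal form can be blown up to a manifold with corners, where the same corrections become smooth. This produces the Poisson algebra.

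\subsection{Outline}
Section \ref{sec_strat} contains the definitions and embeds K\"ahler spaces in symplectic manifolds. Section \ref{sec_isotopy} proves the isotopy lemma and the two stability results. Section \ref{sec_conical} proves the global and local normal forms. Section \ref{sec_poisson} constructs the Poisson algebra.

\section{Symplectic stratified subsets}\label{sec_strat}
The Hamiltonian vector field of $H$ is defined by $\iota_{V_H}\omega=dH$. Symplectic manifolds carry a compatible Riemannian metric, so that $|V_H|=|dH|$. The letter $C$ denotes constants which are uniform near the point under discussion.

A positive function on a manifold is \emph{small enough} if it lies below a suitable positive continuous function. Below any such function there is a smooth $s>0$ with $|ds|\le1$: take a linear combination of a compactly supported partition of unity with small positive coefficients.

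\subsection{Regularity}
\begin{definition}
A \textbf{stratification} of a closed subset $X$ of a manifold $M$ is a partition into embedded submanifolds $S_d$ of dimension $d<\dim M$, the \textbf{strata}, such that each $X^d=\bigcup_{i\le d}S_i$ is closed. Strata may be empty or disconnected. The stratification is \textbf{regular} if for $i<j$ and $p\in S_i$ the following hold in a chart around $p$.
\begin{enumerate}
\item[(b)] If $z_l\in S_i$ and $y_l\in S_j$ tend to $p$, the lines $\R(y_l-z_l)$ tend to $\ell$, and $T_{y_l}S_j$ tends to $L$, then $\ell\subset L$.
\item[(w)] For $z\in S_i$ and $y\in S_j$ near $p$, each $u\in T_zS_i$ satisfies
\[
\dist(u,T_yS_j)\le C\,|y-z|\,|u|.
\]
\end{enumerate}
\end{definition}

We use two known facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} A complex analytic set has a Whitney stratification with complex analytic strata \cite{W2}. Every such stratification satisfies (w) \cite[Chapter~V]{T}. It is therefore regular, once strata of equal dimension are united.
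\item\label{R2} The preimage of a regular stratification under a smooth map transverse to its strata is regular. Apply stability under transverse intersection \cite{OT} to the graph of the map.
\end{enumerate}

\begin{definition}\label{symplectic}
A \textbf{symplectic stratified subset} of $(M,\omega)$ is a closed subset with a regular stratification such that every tangent space of a stratum, and every limit of such spaces, is a symplectic subspace.
\end{definition}

\begin{example}
A nowhere dense closed complex analytic subset of a K\"ahler manifold is a symplectic stratified subset, by \ref{R1} and because limits of complex subspaces are complex.
\end{example}

\subsection{Control data}
A \textbf{tube} of $S_d$ is an open set $T_d\subset M\setminus X^{d-1}$ identified with the open unit disc bundle of a Euclidean vector bundle over $S_d$, with $S_d$ as the zero section. We write $\pi_d$ for the projection, $r_d$ for the norm, and $m_d^u$ for multiplication by $u\in[0,1]$. The \textbf{fiber spheres} are the level sets of $(\pi_d,r_d)$ with $r_d>0$. Polar coordinates give
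\begin{equation}\label{polar}
T_d\setminus S_d\simeq\Sigma_d\times(0,1),
\end{equation}
where $\Sigma_d$ is the unit sphere bundle.

\begin{definition}\label{control}
Tubes $T_d$ of the strata form \textbf{control data} if, for $i<j$, every fiber of $\pi_j$ which meets $T_i$ lies in a fiber sphere of $T_i$.

The control data are \textbf{conical along $S_i$} if for all $j>i$, in the coordinates \eqref{polar} on $T_i\setminus S_i$, the sets $S_j$ and $T_j$ are products with $(0,1)$, and $m_j^u$ and $r_j$ do not depend on the second coordinate. They are \textbf{conical} if they are conical along every stratum.
\end{definition}

Every regular stratification has control data, by Mather \cite[Proposition~7.1]{M} and a shrinking of the tubes. Given a smooth $s\colon S_d\to(0,1]$, we may replace $T_d$ by $\{r_d<s\circ\pi_d\}$ and $r_d$ by $r_d/(s\circ\pi_d)$, and the tubes remain control data.

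\begin{rem}
With $\rho_d=r_d^2$, conical control data satisfy the identities which define commutative tangential control data in \cite{Z}. We use disc bundles in place of the complete tubular neighbourhoods of \cite{Z}.
\end{rem}

\subsection{K\"ahler spaces}
A function on a reduced complex space $X$ is smooth if it extends smoothly in local embeddings. A \textbf{K\"ahler form} is given by an open cover $\{U_a\}$, embeddings $\iota_a$ of $U_a$ as analytic subsets of open sets in $\C^{N_a}$, and smooth strictly plurisubharmonic functions $\varphi_a$ on these open sets. One requires that $\varphi_a-\varphi_b$ is the real part of a holomorphic function on $U_a\cap U_b$.

Put $\alpha_a=d^c\varphi_a$. On the strata we have $\omega=d\alpha_a$ and $\alpha_a-\alpha_b=df_{ab}$, with $f_{ab}=-f_{ba}$ smooth on $U_a\cap U_b$. The functions $c_{abc}=f_{ab}+f_{bc}+f_{ca}$ are locally constant and define the class $[\omega]\in H^2(X;\R)$.

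\begin{lem}\label{embedding}
Let $X$ be a compact complex space with a Whitney stratification by complex analytic strata. There is an embedding $X\subset\R^N$, for which the stratification is regular, with the following properties.
\begin{enumerate}
\item Each K\"ahler form $\omega$ is the restriction to the strata of a closed $2$-form $\Omega$ on a neighbourhood $U$ of $X$.
\item Each limit of tangent spaces of a stratum has a complex structure, independent of $\omega$, for which $\Omega$ is positive.
\item If $[\omega_0]=[\omega_1]$, then $\Omega_1-\Omega_0$ is exact near $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a finite cover by local embeddings $\iota_a$ and a smooth partition of unity $\chi_a$ on $X$ subordinate to it. Embed $X$ by $F=(\chi_a,\chi_a\iota_a)_a$. Where $\chi_a\ne0$, the map $F$ is locally $\iota_a$ followed by a smooth embedding of an open subset of $\C^{N_a}$. So the image is regular by \ref{R1}, and smooth functions on $X$ extend to $\R^N$.

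Now let the cover be a finite one defining $\omega$, and extend the partition of unity to a neighbourhood of $X$. Put $u_a=\sum_c\chi_cf_{ac}$. Then
\[
f_{ab}=u_a-u_b+\sum_c\chi_cc_{abc},\qquad \alpha_a=\sum_b\chi_b\alpha_b+\sum_b\chi_b\,df_{ab}.
\]
Hence, on the strata in $U_a$,
\[
\omega=d\Bigl(\sum_b\chi_b(\alpha_b-du_b)\Bigr)+\sum_{b,c}c_{abc}\,d\chi_b\wedge d\chi_c .
\]
The $1$-form in parentheses extends to $\R^N$. After shrinking the cover, $c$ extends to a \v{C}ech cocycle on a neighbourhood of the compact set $X$. The last sum is the closed form which represents this cocycle in de Rham cohomology. This proves (1). A class which vanishes on $X$ vanishes on a neighbourhood of $X$, which proves (3).

Finally, $\iota_a\circ F^{-1}$ and its inverse both extend smoothly. They therefore identify the limits of tangent spaces in $\R^N$ with those in $\C^{N_a}$. The latter are complex, and holomorphic changes of embedding preserve their complex structures. By continuity, $\Omega$ corresponds on them to $dd^c\varphi_a$. This proves (2).
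\end{proof}

Let $\lambda$ be the tautological form on $T^*U$, and let $p\colon T^*U\to U$ be the projection. The form $d\lambda+p^*\Omega$ is symplectic and restricts to $\Omega$ on the zero section. We obtain:

\begin{cor}\label{kahler}
Every compact K\"ahler space, with the forms on its strata, is a symplectic stratified subset of a symplectic manifold.
\end{cor}

\section{A symplectic isotopy lemma}\label{sec_isotopy}
Let $(N,\omega)$ be a symplectic manifold of dimension $2n$, and let $I$ be an open interval with coordinate $t$. For a function $H$ on $N\times I$, the vector field $V_H$ is formed on each slice $N\times\{t\}$.

\begin{definition}
A \textbf{symplectic family} is a closed subset $\X\subset N\times I$ with a regular stratification such that:
\begin{enumerate}
\item $t$ is a submersion on every stratum $Y$;
\item the spaces $K_y=T_yY\cap\ker dt$, and all their limits, are symplectic.
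\end{enumerate}
We write $X_t\subset N$ for the slice of $\X$ at time $t$.
\end{definition}

Let $P_y$ be the projection of $TN$ onto the symplectic orthogonal $K_y^\omega$ along $K_y$. By (2), its norm is locally bounded on $\X$. The \textbf{normal velocity} $\nu(y)$ is the unique vector in $K_y^\omega$ with $\partial_t+\nu(y)\in T_yY$. Thus $\partial_t+u$ is tangent to $Y$ if and only if $P_yu=\nu(y)$.

Suppose that $\partial_t+u$ is at distance $\delta\le1/2$ from $T_yY$. Rescaling the nearest tangent vector, we find $\partial_t+u'\in T_yY$ with $|u'-u|\le2\delta(1+|u|)$. Therefore
\begin{equation}\label{defect}
|\nu(y)-P_yu|\le2\,\|P_y\|\,\delta\,(1+|u|).
\end{equation}
Together with (w), this shows that $\nu$ is locally bounded on $\X$.

\subsection{Hamiltonians tangent to a family}
\begin{lem}\label{thin}
Let $Y$ be a submanifold which is closed in a Riemannian manifold $W$. Let $\xi$ be a smooth section of its conormal bundle, and let $\eta>0$ be continuous on $Y$. There is a smooth function $h$ on $W$ with $h=0$ and $dh=\xi$ along $Y$, and with the following property. For each $x\in\supp h$ there is $y\in\supp\xi$ such that
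\[
\dist(x,y)\le\eta(y),\qquad|h(x)|\le\eta(y),\qquad|dh(x)|\le C_0|\xi(y)|+\eta(y).
\]
Here $C_0$ is an absolute constant.
\end{lem}
\begin{proof}
Fix a smooth $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. In normal exponential coordinates $(y,v)$ put
\[
h(y,v)=\chi\bigl(|v|/\epsilon(y)\bigr)\,\xi_y(v),
\]
where $\epsilon>0$ is smooth and $|d\epsilon|\le1$. If $\epsilon$ is small enough, the closed disc bundle of radius $\epsilon$ is closed in $W$, and the coordinates are almost isometric on it. The derivative of the cutoff is $O(1/\epsilon)$, while $|\xi_y(v)|\le\epsilon|\xi_y|$. Thus $|dh|\le C_0|\xi_y|+2\epsilon|\nabla\xi|$, and the bounds hold for $\epsilon$ small enough.
\end{proof}

\begin{prop}\label{hamiltonian}
Let $\X$ be a symplectic family, and let $O$ be an open set containing the closure of $\{\nu\ne0\}$. There is a $C^1$ function $H$, supported in $O$ and smooth outside $\X$, such that $V=V_H$ has the following properties.
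\begin{enumerate}
\item For each stratum $Y$ there is a smooth function $H_Y$, defined near $Y$, such that $\partial_t+V_{H_Y}$ is tangent to $Y$ and, near each point of $Y$,
\[
|V-V_{H_Y}|\le C\dist(\cdot,Y).
\]
\item $V=\nu$ on the nonempty stratum of least dimension.
\item Suppose that $\|P\|\le k$ and $|\nu|\le b$ on $\X\cap O$, for a constant $k$ and a continuous $b\colon O\to(0,1]$. Then $H$ can be chosen with $|V|\le cb$ on $O$, where $c$ depends only on $k$ and $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y_j$ be the stratum of dimension $j$. By ascending induction we construct functions $h_j$, smooth outside $\X^{j-1}$ and zero on $\X^j$. Write $V_{<j}$ and $V_{\le j}$ for the vector fields of the corresponding partial sums.

\underline{Construction of $h_j$}: The field $V_{<j}$ is smooth on $W=(N\times I)\setminus\X^{j-1}$, and $Y_j$ is closed in $W$. Along $Y_j$ put
\[
D=\nu-PV_{<j},\qquad\xi=\iota_D\omega-\omega(D,\nu)\,dt .
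\]
Since $D\in K^\omega$, the covector $\xi$ vanishes on $K$. It also vanishes on $\partial_t+\nu$, so it is conormal to $Y_j$. We have $|\xi|\le|D|(1+|\nu|)$.

Let $h_j$ be given by Lemma \ref{thin}, with $\eta$ at most $\delta/2$ and at most $\delta^2$, where $\delta=\dist(\cdot,\X^{j-1})$. Extend $h_j$ by zero on $\X^{j-1}$. Along $Y_j$ we have $V_{h_j}=D$, so $PV_{\le j}=\nu$. Thus $\partial_t+V_{\le j}$ is tangent to $Y_j$.

By induction $D$ vanishes outside a closed subset of $N\times I$ contained in $O$. So $h_j$ is supported in $O$ if $\eta$ is small enough.

\begin{claim}
If $i<j$, then near each $p\in Y_i$ we have
\[
|dh_j|\le C\dist(\cdot,Y_i),\qquad|h_j|\le C\dist(\cdot,Y_i)^2 .
\]
\end{claim}
We use induction on $j$. Let $y\in Y_j$ be near $p$, and let $z\in Y_i$ be nearest to $y$. The field $V_{\le i}$ is smooth near $p$. By the claim for $h_{i+1},\dots,h_{j-1}$,
\[
|V_{<j}(y)-V_{\le i}(z)|\le C|y-z| .
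\]
The vector $\partial_t+V_{\le i}(z)$ is tangent to $Y_i$. By (w), the vector $\partial_t+V_{<j}(y)$ is within $C|y-z|$ of $T_yY_j$. Now \eqref{defect} gives $|D(y)|\le C|y-z|$, and hence $|\xi(y)|\le C\dist(y,Y_i)$.

If $x$ and $y$ are as in Lemma \ref{thin}, the bound $\eta\le\delta/2$ gives
\[
\dist(y,p)\le2\dist(x,p),\qquad\dist(y,Y_i)\le2\dist(x,Y_i).
\]
The claim now follows from the estimates of that lemma.

By the claim, each $h_j$ is $C^1$ on $N\times I$. The function $H=\sum_jh_j$ satisfies (1) with $H_{Y_i}=\sum_{j\le i}h_j$, and it satisfies (2) by construction.

For (3), suppose that $|V_{<j}|\le c_jb$. Then $|\xi|\le2(1+kc_j)b$. On $\supp\xi$, choose $\eta$ so small that $\eta\le b$ and that $b(y)\le2b(x)$ whenever $\dist(x,y)\le\eta(y)$. Then $|V_{\le j}|\le c_{j+1}b$, where $c_{j+1}$ depends only on $c_j$ and $k$. There are at most $2n$ steps.
\end{proof}

\subsection{Integrating the Hamiltonian}
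\begin{lem}\label{flow}
The vector field $\partial_t+V$ of Proposition \ref{hamiltonian} has unique integral curves and a continuous local flow. The flow preserves every stratum and the complement of $\X$. On each of these it is smooth and maps slices to slices symplectically.
\end{lem}
\begin{proof}
Outside $\X$ the Hamiltonian is smooth, so let $p$ lie in a stratum $Y$. On $Y$ the field equals the smooth tangent field $\partial_t+V_{H_Y}$. Hence there is an integral curve $\gamma$ through $p$ inside $Y$. Any other integral curve $\gamma_1$ through $p$ satisfies $|\dot\gamma_1-\dot\gamma|\le C|\gamma_1-\gamma|$, by property (1). By Gronwall's inequality, $\gamma_1=\gamma$ near $p$.

So integral curves are unique. The set of times which one of them spends in a given stratum, or in the complement of $\X$, is open. Hence it never changes stratum. A continuous vector field with unique integral curves has a continuous local flow, with open domain \cite[Chapter~V]{Ha}.

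The closed form $\omega+dH_Y\wedge dt$ has $\partial_t+V_{H_Y}$ in its kernel. Its restriction to $Y$ is therefore preserved by the flow, and on each slice it equals $\omega$.
\end{proof}

\begin{thm}\label{isotopy}
Let $\X\subset N\times I$ be a symplectic family which is proper over $I\supset[0,1]$. There is an isotopy of stratified symplectomorphisms
\[
\phi_t\colon(N,X_0)\to(N,X_t),\qquad t\in[0,1],\quad\phi_0=\operatorname{Id}.
\]
It is the flow of a $C^1$ Hamiltonian supported in any given neighbourhood of $\X$.
\end{thm}
\begin{proof}
Apply Proposition \ref{hamiltonian} to a neighbourhood $O$ of $\X$ whose closure is proper over $I$. The flow of Lemma \ref{flow} then exists on $[0,1]$, in both directions.
\end{proof}

\subsection{Deformations of complex spaces}
\begin{cor}\label{ehresmann}
Let $M$ be a K\"ahler manifold and $B$ a connected complex manifold. Let $\X\subset M\times B$ be a nowhere dense closed analytic subset, proper over $B$, with a Whitney stratification whose strata are complex analytic and submerse onto $B$. Then all the pairs $(M,X_b)$ are stratified symplectomorphic.
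\end{cor}
\begin{proof}
For a smooth path $I\to B$, the map $M\times I\to M\times B$ is transverse to the strata. The preimage of $\X$ is regular by \ref{R1} and \ref{R2}, and the spaces $K_y$ are complex. So Theorem \ref{isotopy} applies.
\end{proof}

\begin{cor}\label{moser}
Let $\omega_0,\omega_1$ be K\"ahler forms on a compact complex space $X$, with the same class in $H^2(X;\R)$. For any Whitney stratification with complex analytic strata, there is a stratified symplectomorphism $(X,\omega_0)\to(X,\omega_1)$ isotopic to the identity.
\end{cor}
\begin{proof}
By Lemma \ref{embedding}, we may write $\Omega_1=\Omega_0+d\alpha$ on $U$. In $(T^*U,d\lambda+p^*\Omega_0)$, let $X_t$ be the image of $X$ under the section $t\alpha$. The total space of this family is a smoothly embedded copy of $X\times I$, so it is regular.

The section $t\alpha$ pulls the symplectic form back to $(1-t)\Omega_0+t\Omega_1$. For $t\in[0,1]$ this form is positive on all limits of tangent spaces of strata. By compactness, the same holds on a slightly larger interval $I$. Apply Theorem \ref{isotopy}, and identify $X_t$ with $X$ by $p$.
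\end{proof}

\section{Conical models}\label{sec_conical}
\begin{thm}\label{conical}
Let $X$ be a compact symplectic stratified subset of $M$. There are a compact symplectic stratified subset $X^c$ with conical control data and a stratified symplectomorphism $(M,X^c)\to(M,X)$. This map can be chosen arbitrarily $C^0$-close to the identity and supported in any given neighbourhood of $X$.
\end{thm}

\subsection{Coning along one stratum}
Let $X$ be any symplectic stratified subset, and let $S=S_d$ be a stratum with compact closure. Fix a tube $T$ of $S$, with projection $\pi$ and norm $|\cdot|$. Given a smooth $s\colon S\to(0,1/4)$ with $|ds|\le1$, put
\[
r(v)=|v|/s(\pi(v)).
\]
We always take $s$ so small that $s\le\dist(\cdot,X^{d-1})$, and that
\[
\dist(v,\pi(v))\le\tfrac12\dist(\pi(v),X^{d-1})\quad\text{whenever }r(v)\le3.
\]
We also require $\{r\le3\}$ to be closed in $M\setminus X^{d-1}$ and to lie in a fixed compact neighbourhood of $\overline S$.

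Fix a smooth nondecreasing function $f$ with $f=3/2$ on $[0,1]$, with $f(\sigma)=\sigma$ for $\sigma\ge2$, and with $f(\sigma)\ge\sigma$ everywhere. Let $N=M\setminus X^d$ and $I=(-1/10,\infty)$. For $\tau\in I$ define a smooth map $R_\tau\colon N\to N$ by
\[
R_\tau(v)=\frac{e^{-\tau}f(e^\tau r(v))}{r(v)}\,v\quad\text{if }0<r(v)\le3,
\]
and as the identity elsewhere. It is the identity where $r\ge2e^{-\tau}$. It maps each fiber sphere in $\{r\le3\}$ diffeomorphically onto a fiber sphere. Where $r\le e^{-\tau}$, it is constant along rays.

\begin{prop}\label{coning}
For a small enough $s$, the set $X'=X^d\cup R_0^{-1}(X)$, stratified by the strata of $X^d$ and the preimages of the other strata, is a symplectic stratified subset. There is a stratified symplectomorphism $(M,X')\to(M,X)$ which is the identity on $X^d$ and outside $\{r<3\}$. It moves points by at most a constant times $\sup s$.
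\end{prop}
\begin{proof}
Put $X_\tau=R_\tau^{-1}(X)\subset N$, and let $\X\subset N\times I$ be the union of these slices.

\underline{Step 1: tangent spaces}. Use a chart $x\in\R^d$ on $S$ and an orthonormal frame of the tube. Write points as $(x,\rho\theta)$, with $\rho>0$ and $|\theta|=1$. Let $y=(x,g\theta)$ lie in a stratum $Y$.

As $g\to0$, with $x$ in a compact set, every limit of $T_yY$ contains $\R^d\times\{0\}$ by (w), and the limit of $(0,\theta)$ by (b). So, given $\epsilon>0$, the following holds for small $g$, locally uniformly in $x$. The space $T_yY$ is spanned by a subspace $L\subset\{0\}\times\theta^\perp$ and by vectors
\[
(e,\alpha(e))\ \ (e\in\R^d),\qquad(0,\theta+\beta),
\]
where $\alpha\colon\R^d\to\theta^\perp$ is linear, $\beta\in\theta^\perp$, and $\|\alpha\|,|\beta|\le\epsilon$. In particular $Y$ is transverse to the fiber spheres, and so each $R_\tau$ is transverse to the strata. By \ref{R2}, the set $\X$ is regularly stratified, and $\tau$ is a submersion on its strata.

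The map $R_\tau$ sends $v=(x,\rho\theta)$ to $y=(x,g\theta)$, where $g=se^{-\tau}f(\sigma)$ and $\sigma=e^\tau\rho/s$. The tangent space of $Y$ is given by $g\,d\theta-\alpha(dx)-\beta\,dg\in L$. Hence the tangent space of the corresponding stratum of $\X$ is given by
\begin{equation}\label{tangent}
\rho\,d\theta-\frac\rho g\bigl(\alpha(dx)+\beta\,dg\bigr)\in L,
\end{equation}
where
\[
dg=f'(\sigma)\,d\rho+e^{-\tau}\bigl(f(\sigma)-\sigma f'(\sigma)\bigr)(ds-s\,d\tau).
\]
The functions $f'$ and $f-\sigma f'$ are bounded. Also $\rho\le g$, $se^{-\tau}\le g$ and $|ds|\le1$. So \eqref{tangent} has two consequences.
\begin{itemize}
\item The tangent space of $X_\tau$ at $v$ is spanned by $L$ and by vectors $(e,O(\epsilon)|e|)$ and $(0,\theta+O(\epsilon))$. It is thus $O(\epsilon)$-close to $T_yY$.
\item There is a tangent vector $\partial_\tau+u$ with $|u|\le C\epsilon\rho$, and $u=0$ if $\sigma\ge2$.
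\end{itemize}

Over a compact neighbourhood of $\overline S$, the closure of the set of tangent spaces of $X$ is a compact set of symplectic subspaces. Fix a compact neighbourhood $\mathcal K$ of this set in the Grassmann bundle, still consisting of symplectic subspaces. Let $k$ bound the symplectic projections associated with $\mathcal K$.

Given any continuous $\eta\colon S\to(0,1]$, we can therefore choose $s$ so small that the following hold for $\tau\in I$ and $v\in X_\tau$ with $r(v)\le3$.
\begin{enumerate}[label=(\roman*)]
\item The tangent space of $X_\tau$ at $v$ lies in $\mathcal K$. In the Grassmann bundle, it is within $\eta(\pi(v))$ of the tangent space of $X$ at $R_\tau(v)$.
\item $|\nu(v,\tau)|\le\eta(\pi(v))\,|v|$.
\end{enumerate}
In particular $\X$ is a symplectic family, and $\nu$ vanishes outside $\{r\le2e^{-\tau}\}$.

\underline{Step 2: $X'$ is a symplectic stratified subset}. By (i), all limits of tangent spaces are symplectic. At points of $N$, regularity follows from \ref{R2}.

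Near $S$ we have $\tau=0$ and $f'(\sigma)=0$, and $g=3s/2$ is locally bounded below. By \eqref{tangent}, each tangent space contains $(0,\theta)$ and vectors $(e,O(\rho)|e|)$. This gives (b) and (w) along $S$.

Take $\eta\le\dist(\cdot,X^{d-1})^2$. By (i), the tangent space of $X'$ at $v$, together with its base point, is within $O(\dist(v,X^{d-1})^2)$ of a tangent space of the corresponding stratum of $X$. So (b) and (w) along the strata of $X^{d-1}$ pass from $X$ to $X'$.

\underline{Step 3: the flow}. Apply Proposition \ref{hamiltonian}(3) with
\[
O=\{r<\tfrac52e^{-\tau}\},\qquad b=(\eta\circ\pi)\,|\cdot| .
\]
We obtain $V$, supported in $O$, with $|V|\le cb$. The constant $c$ does not depend on $\eta$. So we may choose $\eta$ small enough that on $O$
\[
|V|\le|v|,\qquad\bigl|V(\log|v|)\bigr|\le\tfrac14,\qquad|d\pi(V)|\le\tfrac1{12}|v| .
\]
Since $|ds|\le1$ and $r\le3$, this implies
\begin{equation}\label{speed}
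|V(\log s\circ\pi)|\le r/12,\qquad|V(\log r)|\le\tfrac12 .
\end{equation}

Consider trajectories for $\tau\ge0$. Points outside $\{r<5/2\}$ do not move, and any other trajectory moves only while $r\le3e^{-\tau}$. By \eqref{speed}, the function $s\circ\pi$ changes along it by a factor of at most $2$, and $r$ is bounded below on bounded time intervals. Thus it stays in a compact subset of $N$ on such intervals, in either time direction. By Lemma \ref{flow}, we get stratified symplectomorphisms
\[
\psi_\tau\colon(N,X_0)\to(N,X_\tau),\qquad\tau\ge0.
\]

\underline{Step 4: the limit}. Along a trajectory, $\log(e^\tau r)$ increases at rate at least $1/2$. A trajectory which starts at radius $r_0$ is therefore outside $O$, and stationary, for all $\tau\ge2\log(3/r_0)$. Also, a point of radius $r$ is a zero of $V$ for all $\tau\ge\log(3/r)$.

Hence $\psi_\tau$ and $\psi_\tau^{-1}$ are both independent of $\tau$ on any given compact set, once $\tau$ is large. So is $X_\tau$, which there agrees with $X$. The limit of $\psi_\tau$ is thus a stratified symplectomorphism $\psi\colon(N,X_0)\to(N,X\cap N)$.

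It remains to extend $\psi$ by the identity on $X^d$. Consider a trajectory along which $(s\circ\pi,r)$ goes from $(s_0,r_0)$ to $(s_\infty,r_\infty)$. Its speed is at most $|v|=(s\circ\pi)\,r$, so its length is at most
\[
2s_0\int_0^\infty\min\bigl(r_0e^{\tau/2},3e^{-\tau}\bigr)\,d\tau\le C_1s_0r_0^{2/3},
\]
with $C_1$ an absolute constant. It is stationary from time $\log(3/r_\infty)$ on, so \eqref{speed} gives $r_0\le(3r_\infty)^{1/2}$. Moreover $s_0\le2s_\infty$.

If a point of $\{0<r\le3\}$ tends to $X^d$, then the product $(s\circ\pi)\,r$ tends to zero at that point. So the length tends to zero when either endpoint tends to $X^d$. Thus $\psi$ and $\psi^{-1}$ both extend continuously by the identity. The same bound controls the displacement.
\end{proof}

\subsection{Proof of Theorem \ref{conical}}
Choose control data for $X$. We use descending induction on $d$.

\underline{Assumption for step $d$}: The control data are conical along $S_j$ for all $j>d$. For large $d$ this is vacuous.

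\underline{Step $d$}: Apply Proposition \ref{coning} with $T=T_d$, and write $R=R_0$. We construct control data for $X'$.

Keep the tubes $T_i$ for $i<d$, and take $T_d'=\{r<1\}$ with norm $r$. For $j>d$ put
\[
T_j'=R^{-1}(T_j),\qquad r_j'=r_j\circ R .
\]
The maps $m_j^u$ preserve the fiber spheres of $T_d$, and $R$ is a diffeomorphism between fiber spheres. So there are unique maps ${m'}_j^u$ on $T_j'$ which preserve these spheres, agree with $m_j^u$ outside $\{r\le3\}$, and satisfy
\[
R\circ{m'}_j^u=m_j^u\circ R .
\]
They are smooth. The map $v\mapsto({m'}_j^0(v),R(v))$ identifies $T_j'$ with the pullback of the disc bundle $T_j$ by $R\colon S_j'\to S_j$. So $T_j'$ is a tube of $S_j'$. We check the required properties.
\begin{itemize}
\item The fibers of $\pi_j'$ which meet $T_d'$ lie in fiber spheres of $T_d'$, by construction.
\item For $i<d$, the map $R$ moves points within fibers of $\pi_d$, so it preserves $T_i$, $\pi_i$ and $r_i$. Hence the fibers of $\pi_j'$ which meet $T_i$ lie in fiber spheres of $T_i$.
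\item For $j>d$, the map $R$ takes each fiber of $\pi_j'$ isomorphically onto a fiber of $\pi_j$. It intertwines the new and old strata, tubes, norms and multiplications of all indices $\ge j$. Hence the control conditions among these indices, and conicality along $S_j'$, are inherited.
\item On $T_d'\setminus S_d$ the map $R$ depends only on the first coordinate in \eqref{polar}. Hence the data are conical along $S_d$.
\end{itemize}
This is the assumption for step $d-1$. The required map is the composition of the finitely many maps given by Proposition \ref{coning}. \qed

\subsection{The local model}
For $K\subset S^{2m-1}$, let $\operatorname{Cone}(K)\subset\R^{2m}$ consist of $0$ and the rays through $K$.

\begin{thm}\label{darboux}
Let $X$ be a symplectic stratified subset of $M^{2k+2m}$, and let $p\in S_{2k}$. There is a compact stratified subset $K$ of the standard contact sphere $S^{2m-1}$, whose strata are contact submanifolds, with the following property. The germ of $(M,X)$ at $p$ is stratified symplectomorphic to the germ at $0$ of
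\[
\bigl(\R^{2k}\times\R^{2m},\ \R^{2k}\times\operatorname{Cone}(K)\bigr).
\]
\end{thm}
\begin{proof}
Choose Darboux coordinates $(x,y)$ centred at $p$, in which $S_{2k}=\{y=0\}$ and no lower stratum appears. By (w), near $0$ each tangent space of a stratum has the form
\[
\{(e,\alpha(e)):e\in\R^{2k}\}\oplus L,\qquad L\subset\{0\}\times\R^{2m},
\]
where $\|\alpha\|$ is as small as we like.

Let $N$ be a small ball around $0$ and let $I=(-1,2)$. For $t\in I$, the map $(x,y)\mapsto(tx,y)$ on $N$ is transverse to the strata. The preimage $X_t$ of $X$ has tangent spaces $\{(e,t\alpha(e))\}\oplus L$, which are uniformly close to those of $X$. So the sets $X_t$ form a symplectic family.

Its lowest stratum is $\{y=0\}\times I$, on which $\nu=0$. By Proposition \ref{hamiltonian}(2) the origin is stationary, so the flow of Lemma \ref{flow} is defined near $0$ for $t\in[0,1]$. It identifies the germ of $X_1=X$ with the germ of
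\[
X_0=\R^{2k}\times X^\perp,\qquad X^\perp=\{y:(0,y)\in X\}.
\]

The slice $X^\perp$ is regular by \ref{R2}. It is a symplectic stratified subset of a small ball, because a subspace $\R^{2k}\oplus L$ is symplectic exactly when $L$ is. Apply Proposition \ref{coning} to its stratum $\{0\}$, with a round ball as the tube. This replaces the germ of $X^\perp$ by that of a cone $\operatorname{Cone}(K)$. Take the product of the resulting map with the identity of $\R^{2k}$.

The strata of the cone are symplectic, and the radial Liouville field is tangent to them. So the strata of $K$ are contact.
\end{proof}

\begin{rem}
There is also a version along a whole stratum $S$ of a compact $X$. By the symplectic neighbourhood theorem, $S$ has a tube in which $\omega$ is the minimal coupling form of the symplectic normal bundle. Proposition \ref{coning} makes $X$ invariant under fiberwise scaling near $S$ in this tube. For reduced spaces, compare \cite[Section~8]{SL}.
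\end{rem}

\section{The Poisson algebra}\label{sec_poisson}
If two functions are smooth on each stratum, their Poisson bracket and Hamiltonian vector fields can be formed on each stratum separately. We call these \emph{stratumwise}.

\begin{thm}\label{poisson}
Let $X$ be a compact symplectic stratified subset, for example a compact K\"ahler space. There is a unital subalgebra $\P\subset C^0(X)$ with the following properties.
\begin{enumerate}
\item Elements of $\P$ are smooth on the strata, and $\P$ is closed under the stratumwise Poisson bracket.
\item $\P$ is dense in $C^0(X)$. If $f_1,\dots,f_l\in\P$ and $F\in C^\infty(\R^l)$, then $F(f_1,\dots,f_l)\in\P$.
\item Every compactly supported smooth function on a stratum is the restriction of an element of $\P$.
\item For $f\in\P$, the stratumwise Hamiltonian flows are complete. They form a continuous flow on $X$ which preserves $\P$.
\end{enumerate}
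\end{thm}

Property (1) is the definition of a stratified symplectic space in \cite{SL}. Properties (2) and (3) exclude trivial choices such as the constants. By (3) and (4), the orbits of the group generated by the Hamiltonian flows are the connected components of the strata.

The statement is invariant under stratified symplectomorphisms. By Theorem \ref{conical}, we may and do assume that $X\subset M$ has conical control data.

\subsection{Blowing up the strata}
We use the standard resolution of a space with control data by a manifold with corners; see for example \cite{ALMP}. Starting with $M_0=M$, we construct manifolds with corners $M_d$ and proper smooth surjections $\beta_d\colon M_d\to M$. The map $\beta_d$ identifies the interior of $M_d$ with $M\setminus X^{d-1}$. For $j\ge d$, the strata $S_j$ and their tubes extend to $M_d$, are products near each boundary hypersurface, and still satisfy Definition \ref{control}. The extension $\widetilde S_d$ of $S_d$ is compact.

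Given $M_d$, let $M_{d+1}$ be its radial blow-up along $\widetilde S_d$. That is, replace the extended tube of $S_d$ by $\widetilde\Sigma_d\times[0,1)$, where $\widetilde\Sigma_d$ is its unit sphere bundle. By conicality, the data of index $j>d$ do not depend on the second coordinate. So they extend as required.

Let $\varrho_d\ge0$ be a smooth function on $M_{d+1}$ which equals $r_d$ near the new boundary hypersurface and is positive elsewhere. If $S_d$ is empty, take $M_{d+1}=M_d$ and $\varrho_d=1$. Then
\[
w_d=\varrho_0\cdots\varrho_{d-1}
\]
is a product of defining functions of the boundary hypersurfaces of $M_d$. Write $\beta\colon\widetilde M\to M$ for the last stage. Each $\beta^{-1}(X^d)$ is a union of boundary hypersurfaces.

A \textbf{$b$-field} is a smooth vector field tangent to all boundary hypersurfaces. In polar coordinates one sees that a $b$-field on $M_d$ tangent to $\widetilde S_d$ lifts to a $b$-field on $M_{d+1}$. One also sees that $\varrho_d$ times any $b$-field on $M_d$ defines a $b$-field on $M_{d+1}$.

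\begin{lem}\label{Lambda}
Multiplication by $w_d$ over the interior extends to a smooth bundle map $\Lambda\colon\beta_d^*TM\to TM_d$ which takes sections to $b$-fields. Along $\widetilde S_d$, the induced map from $\beta_d^*TM$ to the normal bundle of $\widetilde S_d$ is surjective, and its kernel $\widetilde K$ is a symplectic subbundle.
\end{lem}
\begin{proof}
The first assertion follows by induction from the preceding observation.

We next show, by induction on $d$, that for $j\ge d$ the map $w_d^{-1}d\beta_d$ extends smoothly to the subbundle $\ker d\pi_j$ over the extended tube of $S_j$. This is trivial for $d=0$. To pass from $d$ to $d+1$, let $j>d$.

Away from the new boundary hypersurface, the assertion follows from the case $(d,j)$. Near it, $\ker d\pi_j$ is tangent to the fiber spheres of the tube of $S_d$. The blow-down map $M_{d+1}\to M_d$ sends a smooth field tangent to these spheres to $\varrho_d$ times a smooth section of the pullback of $\ker d\pi_d$. So the assertion follows from the case $(d,d)$.

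For $\zeta\in\ker d\pi_d$ we have $\Lambda(w_d^{-1}d\beta_d\,\zeta)=\zeta$, over the interior and hence everywhere. These vectors span the normal bundle of $\widetilde S_d$, which proves surjectivity. So $\widetilde K$ is a subbundle, and over the interior it equals $TS_d$. Its other fibers are limits of tangent spaces of $S_d$, and are symplectic by Definition \ref{symplectic}.
\end{proof}

\subsection{Admissible functions}
In this subsection, $M\setminus X$ counts as a stratum.

\begin{definition}
A compactly supported function $f$ on $M$ is \textbf{admissible} if:
\begin{enumerate}
\item $f$ is smooth on each stratum, and $f\circ\beta$ is smooth on $\widetilde M$;
\item there is a $b$-field $\widetilde V_f$ on $\widetilde M$ with $d\beta(\widetilde V_f)=V_f\circ\beta$, where $V_f$ is the stratumwise Hamiltonian vector field.
\end{enumerate}
We write $\A$ for the set of admissible functions.
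\end{definition}

Since $\beta$ is proper and surjective, it is a quotient map. So admissible functions are continuous.

\begin{prop}\label{enough}
Every $f_0\in C_c^\infty(M)$ can be uniformly approximated by admissible functions. If $f_0$ vanishes near $X^{d-1}$, there is an admissible function which agrees with $f_0$ on $S_d$.
\end{prop}
\begin{proof}
We construct $f=f_0+\sum_dw_d^2g_d$, where $g_d\in C_c^\infty(M_d)$ vanishes on $\widetilde S_d$. Let $f_{<d}$ and $f_{\le d}$ be the partial sums. They are smooth on $M_d$.

\underline{Assumption for step $d$}: The Hamiltonian vector field of $f_{<d}$ on the interior of $M_d$ extends to a $b$-field $\zeta$.

\underline{Step $d$}: By Lemma \ref{Lambda}, there is a smooth section $\xi$ of $\widetilde K^\omega$ such that $\zeta+\Lambda\xi$ is tangent to $\widetilde S_d$. The covector $\iota_\xi\omega$ vanishes on $\widetilde K$. So it equals $\gamma\circ\Lambda$ for a smooth section $\gamma$ of the conormal bundle of $\widetilde S_d$. Choose $g_d$ with $g_d=0$ and $dg_d=\gamma$ along $\widetilde S_d$.

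Over the interior,
\[
d(w_d^2g_d)=w_d\Bigl(dg_d\circ\Lambda+2g_d\,\frac{dw_d}{w_d}\circ\Lambda\Bigr).
\]
The expression in parentheses is a smooth section of $\beta_d^*T^*M$, because $\Lambda$ takes sections to $b$-fields. Along $\widetilde S_d$ it equals $\iota_\xi\omega$. So the Hamiltonian vector field of $w_d^2g_d$ is $w_d\xi_d$, where $\xi_d$ is a smooth section of $\beta_d^*TM$ which extends $\xi$.

The Hamiltonian vector field of $f_{\le d}$ therefore extends to the $b$-field $\zeta+\Lambda\xi_d$. This field is tangent to $\widetilde S_d$, so it lifts to $M_{d+1}$. This is the assumption for step $d+1$.

The term $w_d^2g_d$ vanishes over $X^d$. So $f$ descends to $M$, and it agrees on $S_d$ with $f_{\le d}$, which is smooth near $S_d$. The final $b$-field $\widetilde V$ satisfies
\[
d\beta(\widetilde V)=V_{f_0}\circ\beta+\sum_jw_j\xi_j .
\]
Over a point of $S_d$ the terms with $j>d$ vanish. What remains is the Hamiltonian vector field in $M$ of $f_{\le d}$ at that point. This field is tangent to $S_d$, so it is the Hamiltonian vector field of $f|_{S_d}$. Hence $f$ is admissible.

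We may multiply $g_d$ by a cutoff equal to $1$ near $\widetilde S_d$, and so make $w_d^2g_d$ uniformly small. If $f_0$ vanishes near $X^{d-1}$, we may take $g_i=0$ for $i<d$, and then $f=f_0$ on $S_d$.
\end{proof}

\subsection{Proof of Theorem \ref{poisson}}
Let $\P$ consist of the restrictions to $X$ of admissible functions.

If $f_1,\dots,f_l\in\A$ and $F$ is smooth with $F(0)=0$, then $F(f_1,\dots,f_l)$ is admissible. Its $b$-field is
\[
\sum_i\bigl(\partial_iF(f_1,\dots,f_l)\circ\beta\bigr)\,\widetilde V_{f_i}.
\]
A function in $C_c^\infty(M)$ which equals $1$ near $X$ is admissible. Hence $\P$ is a unital algebra, closed under smooth composition. Proposition \ref{enough} gives density and property (3).

Let $f,g\in\A$. The open faces of $\widetilde M$, including its interior, partition $\widetilde M$. Each of them is mapped smoothly by $\beta$ into a single stratum. The fields $\widetilde V_f,\widetilde V_g$ are tangent to each face, and are $\beta$-related there to the smooth fields $V_f,V_g$ on that stratum. Therefore
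\[
\{f,g\}\circ\beta=\widetilde V_g(f\circ\beta),
\]
which is smooth on $\widetilde M$. Moreover, the $b$-field $[\widetilde V_g,\widetilde V_f]$ is $\beta$-related to $[V_g,V_f]=V_{\{f,g\}}$. So $\{f,g\}\in\A$. The bracket is stratumwise, so its restriction to $X$ depends only on $f|_X$ and $g|_X$. This proves (1).

Finally, $\widetilde V_f$ is a compactly supported $b$-field. Its flow $\widetilde\Phi^t$ is complete and preserves the open faces. The map $\beta$ sends its integral curves to integral curves of $V_f$ in the strata. So the stratumwise flow $\Phi^t$ is complete, and
\[
\beta\circ\widetilde\Phi^t=\Phi^t\circ\beta.
\]
Since $\beta$ is proper and surjective, $\Phi^t(x)$ is continuous in $(t,x)$. Each $\Phi^t$ is a stratified symplectomorphism covered by a diffeomorphism of $\widetilde M$. It therefore preserves $\A$, and its restriction to $X$ preserves $\P$. This proves (4).

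The case of K\"ahler spaces follows from Corollary \ref{kahler}. \qed

\begin{thebibliography}{99}
\bibitem{ALMP} P.~Albin, \'E.~Leichtnam, R.~Mazzeo and P.~Piazza, \emph{The signature package on Witt spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 241--310.
\bibitem{ACL} P.~Antonini, F.~Cavalletti and A.~Lerario, \emph{A proof of the Hamiltonian Thom Isotopy Lemma}, arXiv:2307.06826.
\bibitem{FMZ} M.~Farajzadeh Tehrani, M.~McLean and A.~Zinger, \emph{Normal crossings singularities for symplectic topology}, Adv. Math. 339 (2018), 672--748.
\bibitem{G} M.~Goresky, \emph{Whitney stratified chains and cochains}, Trans. Amer. Math. Soc. 267 (1981), 175--196.
\bibitem{Ha} P.~Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.
\bibitem{KTZ} Y.~Karshon, S.~B.~Tukachinsky and Y.~Zimhony, \emph{Weinstein neighbourhood theorems for stratified subspaces}, arXiv:2507.04897.
\bibitem{LSV} H.~V.~L\^e, P.~Somberg and J.~Van\v{z}ura, \emph{Poisson smooth structures on stratified symplectic spaces}, arXiv:1011.0462.
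\bibitem{M} J.~Mather, \emph{Notes on topological stability}, Bull. Amer. Math. Soc. 49 (2012), 475--506.
\bibitem{OT} P.~Orro and D.~Trotman, \emph{Regularity of the transverse intersection of two regular stratifications}, in: Real and Complex Singularities, London Math. Soc. Lecture Note Ser. 380 (2010), 298--304.
\bibitem{ST} B.~Siebert and G.~Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005), 959--1020.
\bibitem{SL} R.~Sjamaar and E.~Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. 134 (1991), 375--422.
\bibitem{T} B.~Teissier, \emph{Vari\'et\'es polaires II. Multiplicit\'es polaires, sections planes, et conditions de Whitney}, Lecture Notes in Math. 961 (1982), 314--491.
\bibitem{V} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976), 295--312.
\bibitem{W} H.~Whitney, \emph{Local properties of analytic varieties}, in: Differential and Combinatorial Topology, Princeton Univ. Press, 1965, 205--244.
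\bibitem{W2} H.~Whitney, \emph{Tangents to an analytic variety}, Ann. of Math. 81 (1965), 496--549.
\bibitem{Z} Y.~Zimhony, \emph{Commutative control data for smoothly locally trivial stratified spaces}, arXiv preprint, October 2023.
\bibitem{Z2} Y.~Zimhony, \emph{Stratified subspaces as Lagrangian skeleta}, arXiv:2612.38627.
\end{thebibliography}

\end{document}
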